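# The stable mechanism of chemotactic aggregation is generic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the parabolic-elliptic Patlak-Keller-Segel equation in the plane, for arbitrary mass $M>8\pi$ and without symmetry. We prove that for an open and dense set of initial data, the solution blows up at a single point, by concentrating a single ground state at the Herrero-Velázquez speed. Every collision of bubbles, and every simultaneous blow up at several points, is destroyed by an arbitrarily small perturbation of the data.

## 1. Introduction

### 1.1. Setting of the problem

This paper concerns the nonnegative solutions of
$$
\partial_tu=\nabla\cdot(\nabla u+u\nabla\phi_u),\qquad \nabla\phi_u=\frac{x}{2\pi|x|^2}\star u,\qquad u_{|t=0}=u_0,\qquad x\in\mathbb R^2. \tag{1.1}
$$
The mass $\int u$ is conserved, and is invariant under the scaling symmetry of the equation. The ground states
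$$
Q_\lambda(x)=\frac1{\lambda^2}Q\Big(\frac x\lambda\Big),\qquad Q(y)=\frac8{(1+|y|^2)^2}
$$
are stationary and have mass $8\pi$. For $M>8\pi$ we let
$$
X_M=\Big\{u_0\in L^1(\mathbb R^2):\ u_0\ge0,\ \int u_0=M\Big\},
$$
with the $L^1$ distance. Every solution issued from $X_M$ blows up at a finite time $T=T(u_0)$ [BDP, W]. We ask which singularity is produced by typical data.

### 1.2. Previous results

Herrero and Velázquez [HV1] found a radial solution which concentrates one ground state. Its stability was derived formally in [V1]. It was proved by Raphaël and Schweyer [RS] for radial data close to $Q$, with the speed
$$
\lambda(t)=\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}+O(1)}. \tag{1.2}
$$
Collot, Ghoul, Masmoudi and Nguyen [CGMN1] obtained the non radial stability and the sharp constant. Mizoguchi [M] showed by intersection comparison that radial solutions have no other way to blow up; see [BC] for the resulting radial classification.

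Velázquez [V2] asked for a classification of all singularities, and first expected this mechanism to be the only one. Without symmetry this is false. Solutions may blow up simultaneously at several points [BDPM]. Two bubbles may also collide while they collapse, which concentrates the mass $16\pi$ at a different speed. This was predicted in [SSV] and proved in [CGMN2], where the collision is conjectured to be unstable.

For general data, Suzuki [S1, S2] and Chen, Li and Wang [CLW] proved that each blow up point carries a mass in $8\pi\mathbb N$, and described the weak limits at the parabolic scale. In another direction, Choi and Seo [CS] give settings on bounded domains where the mere occurrence of a singularity is generic.

### 1.3. Connection with generic singularities of other flows

When many singularities coexist, one expects only the stable one to be observed. This principle was established for the one dimensional semilinear heat equation in [HV2], and it is the theme of the work on generic mean curvature flow [CM, CCMS, SX]. From this circle of ideas we take the plan of exciting an unstable direction from the initial time and following it with invariant cones.

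Those works use the comparison principle, or a smooth self similar profile around which to linearize. Neither is available for (1.1). The equation is nonlocal, and its limits at the parabolic scale are sums of Dirac masses.

### 1.4. Statement of the result

**Theorem 1.1 (Generic chemotactic blow up).** *Let $M>8\pi$. There is an open and dense subset $\mathcal G$ of $X_M$ such that the following holds for $u_0\in\mathcal G$.*

*(i) Single bubble: the solution blows up at exactly one point $x_0$, where it concentrates exactly the mass $8\pi$.*

*(ii) Profile: there are $z(t)\to x_0$, $\lambda(t)\to0$ and $u_T\in L^1$ such that*
$$
u(t)-Q_{\lambda(t)}(\cdot-z(t))\to u_T\quad\text{in }L^1(\mathbb R^2)\text{ as }t\to T.
$$

*(iii) Speed: $\lambda(t)$ obeys the law (1.2).*

*Moreover $\mathcal G$ is the set of all data satisfying (i). Hence the data which blow up at two or more points, or which concentrate a mass at least $16\pi$ at some point, form a closed and nowhere dense set.*

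*Comments on the result.*

*1. Stability.* The results of [RS, CGMN1] exhibit an open set of data, near $Q$, with this behavior. Theorem 1.1 says that it occurs on a dense open set at every mass, so no other singularity is stable. In particular the solutions of [BDPM] with several blow up points, and the collision of [CGMN2], are unstable. We do not compute the codimension of the exceptional set.

*2. Topology.* The perturbations used below are smooth and compactly supported. The proof therefore applies unchanged in any Banach space $Y$ with continuous embeddings $\mathcal S(\mathbb R^2)\subset Y\subset L^1$, provided positive Schwartz functions are dense in the nonnegative cone of $Y$. Examples are $L^1((1+|x|^2)dx)$ and $L^1\cap H^k$.

**Notations.** We set $\tau=T-t$ and $s=-\log\tau$, and identify $\mathbb R^2$ with $\mathbb C$. We write $a\approx b$ for $a\lesssim b\lesssim a$. The radial cut off $0\le\chi\le1$ equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. We let
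$$
G_\theta(x)=e^{-|x|^2/4\theta},\qquad \Lambda f=\nabla\cdot(yf),\qquad \delta=\tfrac14 .
$$

### 1.5. Strategy of the proof

*Step 1: Counting bubbles.* Let $8\pi N(u_0)$ be the total mass concentrated at time $T$. A sharp local blow up criterion shows that $T$ is continuous and $N$ is upper semicontinuous. So $\mathcal G=\{N=1\}$ is open, and we must exclude an open set on which $N\geq2$ is constant.

*Step 2: Structure of an arbitrary singularity.* The Gaussian mass of a bubble obeys a transport equation in the variables time and squared scale. Its source is the same at all scales, up to summable errors. Averaging over scales shows that each bubble is a slowly varying ground state. We deduce that the configuration of the bubbles converges, and we obtain (1.2) when $N=1$.

*Step 3: Linearized flow.* The same averaging controls the linearized flow uniformly as the bubbles shrink. Each bubble has its own unstable mode, its second moment, and these modes lie in an invariant cone.

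*Step 4: Conclusion.* Baire's theorem makes these estimates uniform on a smaller open set, and backward uniqueness lets us reach the cone from $t=0$. At a fixed time close to $T$, we then deform the data so as to drive the scale of one bubble to zero while keeping that of another fixed. The deformation is small, which contradicts the simultaneous collapse of all $N$ bubbles.

Section 2 contains step 1, sections 3 and 4 step 2, section 5 step 3, and section 6 step 4.

## 2. Concentration of mass

### 2.1. Known results

Symmetrization gives the weak formulation
$$
\frac d{dt}\int\psi u=\int(\psi_t+\Delta\psi)u-\mathcal B_\psi(u,u),\qquad
\mathcal B_\psi(f,g)=\frac1{4\pi}\iint\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^2}f(x)g(y). \tag{2.1}
$$
In particular, for $\psi$ independent of time,
$$
\Big|\frac d{dt}\int\psi u\Big|\le C(M)\|\nabla^2\psi\|_{L^\infty}. \tag{2.2}
$$
We use the following facts.

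**(K1)** *Cauchy theory* [W, BC]. The problem is locally well posed in $L^1$. Solutions are smooth and positive for $0<t<T$, the flow is continuous in $L^1$, and $T$ is lower semicontinuous.

**(K2)** *$\varepsilon$-regularity* [S1, CLW]. There is $\varepsilon_*(M)>0$ such that if $\int_{B(x_0,\varrho)}u\le\varepsilon_*$ on $[t_0-\varrho^2,t_0]$, then
$$
\varrho^{2+k}|\nabla^ku(t_0,x_0)|\lesssim_k\varrho^{-2}\int_{t_0-\varrho^2}^{t_0}\int_{B(x_0,\varrho)}u .
$$
The linear form of this bound follows from linear parabolic estimates once $\varrho^2u$ is bounded.

**(K3)** *Quantization* [S2], [CLW, Theorems 1.3 and 1.4]. As $t\to T$,
$$
u(t)\rightharpoonup\mu_T=u_T\,dx+\sum_i8\pi N_i\delta_{x_i},
$$
where the sum is finite and nonempty, $N_i\ge1$ are integers, and $u$ is smooth up to time $T$ away from the $x_i$. Every sequence $\varrho_n\to0$ has a subsequence along which
$$
\varrho_n^2u(T+\varrho_n^2t,x_i+\varrho_nx)\rightharpoonup8\pi\sum_{j\le N_i}\delta_{\sqrt{-t}\,p_j}\quad\text{for all }t<0,
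$$
with distinct points $p_j$. We set $N(u_0)=\sum_iN_i$.

**(K4)** *The ground state.* At mass $8\pi$, the free energy $\mathcal F(u)=\int u\log u+\frac12\int u\phi_u$ is scale invariant and is minimized by $Q$ [Be, CL]. The positive integrable solutions of $-\Delta\log U=U$ are the translates of the $Q_\lambda$ [ChL]. Let $\mathcal Mf=f/Q+\phi_f$, with $f$ smooth, $\int f^2/Q<\infty$ and $\int f=0$. Then $\int f\mathcal Mf\ge0$, and $\nabla\mathcal Mf=0$ implies $f\in\operatorname{Span}(\Lambda Q,\partial_1Q,\partial_2Q)$ [RS, Lemma 2.1 and proof of Proposition 2.3].

### 2.2. A sharp local blow up criterion

Local virial criteria are classical, see for instance [BCKZ]. We need one with no loss in the constant $8\pi$. Let $\Psi(\xi)=1-\xi$ on $[0,\frac12]$ and $\Psi(\xi)=\frac12(\frac32-\xi)_+^2$ for $\xi\geq\frac12$. This function is convex and $C^{1,1}$, and
$$
4(\xi\Psi''-\Psi'-\Psi)+\xi\Psi'\ge3\xi\qquad\text{for }0\le\xi<\tfrac32. \tag{2.3}
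$$

**Lemma 2.1.** *There is $\eta_0(M)>0$ such that the following holds. Let $t_0+\varrho^2<T$ and $g_0=\int\Psi(|x-x_0|^2/\varrho^2)u(t_0)$. If $\int_{B(x_0,8\varrho/\eta_0)}u(t_0)\le g_0+\eta_0$, then $g_0<8\pi$.*

*Proof.* Suppose $g_0\ge8\pi$, and let $L=\varrho/\eta_0$. By (2.2), during $[t_0,t_0+\varrho^2]$ the mass in $B(x_0,L)$ is at least $g_0-\eta_0$, and the mass in $B(x_0,4L)$ is at most $g_0+2\eta_0$. Let $\theta=t_0+\varrho^2-t$ and
$$
g(t)=\max_{|z-x_0|\le2L}\int\Psi(|x-z|^2/\theta)u(t).
$$
We show that $\theta g'\ge4(g-8\pi)$ at almost every time where $g\ge g_0-\eta_0$. This forces $g\geq g_0$ throughout, whereas $g\to0$ as $\theta\to0$ because $u$ is smooth.

At such a time any maximizer is interior. Normalize $z=0$, $\theta=1$, and put $\xi=|x|^2$. Let $u_1=u\mathbf 1_{|x|\le1/2}$, $u_2=u-u_1$, $m=\int u_1$, and $\sigma=\int\xi u_1+\int_{\xi<3/2}u_2$. The mass bounds give $m\ge8\pi-C\eta_0$ and $\int u_2/(1+|x|)\lesssim\eta_0$. Criticality in $z$ gives $|\int xu_1|\lesssim\sigma$.

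Let $\psi=\Psi(\xi)$. Then $\mathcal B_\psi(u_1,u_1)=-m^2/2\pi$ and $\mathcal B_\psi(u_2,u_2)=O(\eta_0\sigma)$. In the mixed term, the kernel is smooth in $y\in B(0,\frac12)$, with $y$-derivatives $O(1/(1+|x|))$. A second order expansion at $y=0$ gives $2\mathcal B_\psi(u_1,u_2)=\frac m\pi\int\Psi'u_2+O(\eta_0\sigma)$. Hence
$$
g'\ge\frac{m^2}{2\pi}-4m-\int\xi u_1+\int(4\xi\Psi''-4\Psi'+\xi\Psi')u_2-C\eta_0\sigma .
$$
Now $\frac{m^2}{2\pi}-4m\ge4(m-8\pi)$ and $m=g+\int\xi u_1-\int\Psi u_2$. By (2.3), $g'\ge4(g-8\pi)+(\frac34-C\eta_0)\sigma$. ∎

### 2.3. Semicontinuity

**Proposition 2.2.** *On $X_M$, the blow up time $T$ is continuous and $N$ is upper semicontinuous.*

*Proof.* Let $u_0^n\to u_0$, with blow up times $T_n$ and $T$. By (K1), $\liminf T_n\ge T$. By (K1) and (2.2), $u^n(t_n)\rightharpoonup\mu_T$ narrowly whenever $t_n<T_n$ and $t_n\to T$.

The strong maximum principle gives $u_T>0$ away from the $x_i$. So for all small $\varrho$,
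$$
g_0:=\int\Psi(|x-x_1|^2/\varrho^2)\,d\mu_T>8\pi,\qquad\mu_T\big(\overline B(x_1,8\varrho/\eta_0)\big)<g_0+\eta_0 .
$$
Lemma 2.1 applied to $u^n(t_n)$ yields $\limsup T_n\le T+\varrho^2$. Thus $T_n\to T$, and the final measures of $u^n$ converge narrowly to $\mu_T$. Their atoms have masses in $8\pi\mathbb N$, so they accumulate only at the $x_i$. Therefore $N(u_0^n)\le N(u_0)$ for large $n$. ∎

## 3. Structure of one bubble

### 3.1. Atomic solutions

Fix $M$, $N$ and $d>0$. We say that $u$ is *$\eta$-atomic at time $t$* if there are $N$ points $\zeta_j$, at mutual distances at least $d\sqrt\tau$, such that:

- each disc $B(\zeta_j,\eta\sqrt\tau)$ has mass within $\eta$ of $8\pi$;
- outside these $N$ discs, every disc of radius $\sqrt\tau$ has mass at most $\eta$.

The set of limits in (K3) is compact, so their atoms are uniformly bounded and separated, and they account for the whole mass $8\pi N_i$. Hence every solution admits a $d>0$ such that, for each $\eta$, it is $\eta$-atomic with $N=N(u_0)$ for $t$ close to $T$.

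In sections 3 and 5 we assume that $u$ is $\eta$-atomic on $[t_1,T)$, and consider times with $\tau\le(T-t_1)/100$. Constants do not depend on $u$, $t$ or $\eta$, and $o(1)$ tends to zero with $\eta$, uniformly in $u$ and $t$.

Let $R(t)=r_0\sqrt\tau$, where $r_0=r_0(M,d)$ is small and fixed. We rescale so that $R=1$ at the time under consideration. The center $z_j(t)$ is the unique solution near $\zeta_j$ of
$$
\int\chi_j\,(x-z_j)\,u=0,\qquad \chi_j=\chi\big((x-z_j)/R\big),\qquad r_j=|x-z_j|.
$$
By (2.1), $|z_j'|\lesssim\tau^{-1/2}$. Let $\mathcal O$ be the region where all $r_j\geq\frac18$. By (K2), summed over discs for the second bound,
$$
\|\nabla^ku\|_{L^\infty(\mathcal O)}=o(1),\qquad\|\nabla u\|_{L^1(\mathcal O)}\lesssim1,\qquad\text{hence}\qquad\sup_y\int_{\mathcal O}\frac{|\nabla u(x)|}{|x-y|}dx=o(1). \tag{3.1}
$$
Since $r_0$ is small, Lemma 2.1 with $\varrho=10$ and the monotonicity of $\Psi$ give
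$$
\int\Psi(|x-z'|^2/\theta)u<8\pi\qquad\text{for }|z'-z_j|\le10,\ \theta\le100. \tag{3.2}
$$
For the rest of this section we fix $j$ and omit it.

### 3.2. The Gaussian deficit

For $0<\theta\le100$ let
$$
D(t,\theta)=\theta\Big(8\pi-\max_{|z'-z_j|\le1}\int\Psi(|x-z'|^2/\theta)u\Big)>0 .
$$
The ratio $D/\theta$ is nonincreasing and tends to $8\pi$ as $\theta\to0$. As $\Psi$ is convex, $D$ is concave in $\theta$, so $D(t,\theta')\le2D(t,\theta)$ for $\theta'\le\theta\le50$. Let $z'$ be a maximizer at a scale $\theta\le1$. Subtracting $\Psi(\cdot/\theta)$ from $\Psi(\cdot/100\theta)$ in (3.2) gives
$$
\int_{B(z',10\sqrt\theta)}|x-z'|^2u+\theta\Big|8\pi-\int_{B(z',10\sqrt\theta)}u\Big|\lesssim D(t,\theta). \tag{3.3}
$$

Suppose that $D(t,\theta_*)/\theta_*$ is small for some $\theta_*\le1$, and change the unit of length so that $\theta_*=1$. Define the center $z(t)$ as above with this unit. Put $r=|x-z|$, $\chi=\chi(x-z)$, $G=G_\theta(x-z)$, and
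$$
\Theta(t,\theta)=\theta\Big(8\pi-\int G\chi u\Big),\qquad E(t)=\Theta(t,1).
$$
At the top scale we use $z_j$ and $\chi_j$; the slow variation of $R$ only adds to the cut off errors below.

The function $\Theta$ is concave in $\theta$. It is positive on $(0,2]$ because $G_2\chi\le\Psi(r^2/100)$. The comparison used for (3.3) then gives, for $\theta\le1$,
$$
E\approx D(t,1)\approx\int_{r\le9}r^2u+\Big|8\pi-\int\chi u\Big|,\qquad\theta E\le\Theta\lesssim E,\qquad\int r^2G\chi u=4(\Theta-\theta\Theta_\theta)\lesssim\Theta. \tag{3.4}
$$

We now test with a backward Gaussian, as in [W]. With the origin at $z$, we have $(\Delta-\partial_\theta)(\theta G)=-2G$ and $\mathcal B_{\theta G}(f,g)=-\frac1{8\pi}\iint k_\theta fg$, where
$$
k_\theta=\frac{(xG(x)-yG(y))\cdot(x-y)}{|x-y|^2}=G(x)G(y)+J_\theta,
$$
$$
J_\theta=G(x)(1-G(y))+(G(x)-G(y))\frac{y\cdot(x-y)}{|x-y|^2}.
$$
Both kernels are symmetric. Expanding for $|y|\le|x|$, we find
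$$
|\theta J_\theta-J|+|\theta\partial_\theta(\theta J_\theta)|\lesssim|x||y|\min\Big(1,\frac{|x|^2+|y|^2}\theta\Big),\qquad|J|\lesssim|x||y|, \tag{3.5}
$$
where $4J=|y|^2-(|x|^2-|y|^2)\,y\cdot(x-y)/|x-y|^2$ **does not depend on $\theta$**. The angular mean of $J$ is $\frac14\min(|x|,|y|)^2$, so $\frac1{8\pi}\iint JQQ=2\pi$.

Let $u^i=u\mathbf 1_{r<3}$, $u^e=u-u^i$ and $e(t)=\frac1{8\pi}\iint Ju^iu^i$. Then (2.1) gives
$$
\Theta_\theta-\Theta_t=\frac1{8\pi}\Big(8\pi-\int Gu^i\Big)^2+\frac1{8\pi}\iint J_\theta u^iu^i+\frac12\int G\,(x-z)\cdot(z'+\nabla\phi_{u^e})u^i+O(\theta^{10}E). \tag{3.6}
$$
The last term accounts for the cut off. Testing (2.1) with $\chi\,(x-z)$ gives
$$
z'=-\nabla\phi_{u^e}(z)+O(E). \tag{3.7}
$$

**Lemma 3.1 (Propagation to small scales).** *There are $\varepsilon_1,\gamma>0$ such that if $D(t,1)\le\varepsilon_1$, then:*

*(i) $D(t',1)\approx D(t,1)$ for $|t'-t|\le2$;*

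*(ii) $\Theta(t,\theta)\approx D(t,\theta)\approx D(t,1)$ for $D(t,1)^\gamma\le\theta\le1$.*

*Proof.* Insert (3.4), (3.5), (3.7) and $\int ru^i\lesssim\sqrt E$ into (3.6). We get $|e|\lesssim E$ and, for $E\le\theta\le1$,
$$
\Theta_\theta-\Theta_t=\frac{e(t)}\theta+O(\Theta)+O\big((E/\theta)^{3/2}\big). \tag{3.8}
$$
At $\theta=1$ this gives $|E'|\lesssim E$ as long as $E$ is small, which is (i). We now treat $E$ as a constant on the time window.

Integrate (3.8) over $\theta\in[E^{1/2},E^{1/4}]$ and over a time interval $I$ in the window. Since $0<\Theta\lesssim E$,
$$
|\log E|\,\Big|\int_Ie\Big|\lesssim E\,(|I|+E^{1/4}).
$$
Next integrate (3.8) along the characteristic $\sigma\mapsto(t+\theta-\sigma,\sigma)$, $\sigma\in[\theta,1]$, with $\theta\geq E^{1/4}$. Absorb the term $O(\Theta)$ in a Lipschitz integrating factor $m(\sigma)\approx1$. An integration by parts and the last bound give
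$$
\Big|\int_\theta^1m(\sigma)\,e(t+\theta-\sigma)\frac{d\sigma}\sigma\Big|\lesssim E\,\frac{1+|\log\theta|}{|\log E|}.
$$
Hence $\Theta(t,\theta)\ge cE-C\gamma E$ in the range of (ii), which is $\gtrsim E$ for $\gamma$ small.

Finally let $z''$ be a maximizer for $D(t,\theta)$. Criticality gives $|z''-z|\lesssim E/\sqrt\theta$. Moreover
$$
\Psi(|x-z''|^2/\theta)\le G\chi+C|z''-z|^2/\theta\quad\text{on the support of the left side}.
$$
So $D(t,\theta)\ge\Theta(t,\theta)-CE^2/\theta\gtrsim E$. The upper bounds are already known. ∎

### 3.3. The profile

We return to the top scale $R=1$ and define
$$
\lambda(t)=\Big(8\big/\max_{r\le R}u(t)\Big)^{1/2},\qquad\ell(t)=\log(R^2/\lambda^2).
$$

**Proposition 3.2.** *We have $\lambda^2\lesssim E\lesssim\lambda^{2-\delta}$, $\lambda=o(1)$, and for $r\le4$, $|t'-t|\le1$,*
$$
|\nabla^ku|\lesssim_k\frac{\lambda^{2-\delta}}{(\lambda+r)^{4+k-\delta}},\qquad\frac{\lambda(t')}{\lambda(t)}+\frac{\lambda(t)}{\lambda(t')}\lesssim\Big(1+\frac{|t'-t|}{\lambda(t)^2}\Big)^{\delta}. \tag{3.9}
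$$
*With $\lambda=\lambda(t)$ and $z=z(t)$, we have $\lambda^2u(t+\lambda^2\sigma,z+\lambda y)=Q(y)+o(1)$ in $C^k_{\rm loc}$ of $(\sigma,y)$.*

*Proof.* **step 1** *Iteration.* Fix $\varepsilon_2\le\varepsilon_1$ small, and let $\lambda_*(t)^2$ be the largest $\theta$ with $D=\varepsilon_2\theta$. For $\theta\geq\lambda_*^2$ put $x=\theta/D(t,\theta)$. By Lemma 3.1, passing from $\theta$ to $\theta x^{-\gamma}$ changes $D$ by a bounded factor and replaces $x$ by at most $x^{1-\gamma/2}$. After $O(\log\log x)$ steps we are below $\lambda_*^2$. Hence
$$
\lambda_*^2\lesssim D(t,\theta)\lesssim\lambda_*^2\log^C(e\theta/\lambda_*^2)\qquad\text{for }\lambda_*^2\le\theta\le1. \tag{3.10}
$$
Apply this and Lemma 3.1 (i) at a scale comparable to $|t-t'|+\lambda_*(t)^2+\lambda_*(t')^2$. We obtain the second bound of (3.9) for $\lambda_*$, with any positive exponent.

Let $z_*$ be a maximizer at the scale $\lambda_*^2$. For $\varrho\ge\lambda_*$, a maximizer at the scale $\varrho^2$ lies within $\varrho/2$ of $z_*$, since the discs of radius $\varrho/4$ about both points carry most of the mass. By (3.3), the mass at distance $\approx\varrho$ from $z_*$ is therefore $\lesssim D(t,\varrho^2)/\varrho^2$. In particular $|z-z_*|\lesssim\lambda_*$. Then (K2) gives the first bound of (3.9), with $\lambda_*$, for $r\ge C\lambda_*$.

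**step 2** *Regularity in the core.* For $\varrho=c\lambda_*$ and during a time $\varrho^2$, every disc of radius $\varrho$ in the core has mass at most $8\pi-\varepsilon_2/2$. We follow [W]. Let $g=\int G_\theta(x-x_0)u$, with $x_0$ the center of such a disc and $\theta'=-1$. We have $k_\theta\le\frac12(G(x)+G(y))$, and $|k_\theta|\lesssim\sqrt\theta/\varrho$ unless both points lie in the disc. Hence
$$
\theta g'=-g+\frac1{8\pi}\iint k_\theta uu\le-\frac{\varepsilon_2}{16\pi}g+C\frac{\sqrt\theta}\varrho ,
$$
and so $g\lesssim(\theta/\varrho^2)^c$. Thus (K2) applies at a scale $\approx\lambda_*$. This proves $\lambda\approx\lambda_*$ and (3.9).

**step 3** *The limit.* Along any sequence with $\eta\to0$, a subsequence of the rescaled solutions converges to an entire solution $U$. It has mass $8\pi$ and center of mass $0$, and satisfies (3.9) on $\mathbb R\times\mathbb R^2$ with its own scale $\lambda_U(\sigma)$. By (3.9) and scale invariance, $\mathcal F(U(\sigma))$ is bounded, and it is dissipated at the rate $\int U|\nabla(\log U+\phi_U)|^2$.

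Rescale $U$ by $\lambda_U(\sigma_k)\lesssim|\sigma_k|^\delta$ around times $\sigma_k\to-\infty$. A limit has constant free energy, so it is a ground state by (K4). Thus $\mathcal F(U(-\infty))=\mathcal F(Q)$, which is the minimum. Hence the dissipation of $U$ vanishes identically, and $U=Q$. ∎

Using (3.9) in (3.5) and (3.6), we obtain for $\theta\in[\lambda^2,1]$
$$
e=(2\pi+o(1))\lambda^2,\qquad\theta(\Theta_\theta-\Theta_t)=e+O\big(\lambda^2(\lambda^2/\theta)^{1/4}+\theta E\big). \tag{3.11}
$$

### 3.4. A barrier and an averaging lemma

Let $\omega(0)=0$ and $\omega'(\rho)=20\rho^3(1-\rho)_+$. Then $\omega\approx\min(\rho^4,1)$, and $\omega=1$ for $\rho\ge1$.

**Lemma 3.3 (Barrier).** *If $0<\varrho(t)\le R(t)$ and $-1\le(\varrho^2)'\le0$, then*
$$
(\partial_t+\Delta-\nabla\phi_u\cdot\nabla)\,\omega(r/\varrho)\le\Big(-5\frac{r^3}{\varrho^5}+C\frac{\lambda r}{\varrho^4}\Big)\mathbf 1_{r<\varrho}.
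$$

*Proof.* By (3.9), (3.7) and (3.1), for $r\le R$,
$$
\Big|\nabla\phi_u+z'-4\frac{x-z}{r^2}\Big|\le C\frac{\lambda}{r^2}+\big(C(M,d)r_0^2+o(1)\big)r .
$$
With $\rho=r/\varrho<1$, the main term is $\varrho^{-2}(\omega''-3\omega'/\rho)=-20\rho^3/\varrho^2$. The variation of $\varrho$ contributes at most $10\rho^3/\varrho^2$. The part of the drift error which is linear in $r$ contributes at most $5\rho^3/\varrho^2$, since $r_0$ is small. ∎

**Lemma 3.4 (Averaging over scales).** *Let $0<\lambda^2<\theta_0\le1$ be constants. Assume that for $t\in[-\theta_0,0]$ and $\theta\in[\lambda^2,\theta_0]$,*
$$
|P(t,\lambda^2)|+|e(t)|\le S_1,\qquad\theta|P_\theta|\le S_1+\sqrt\theta S_2,\qquad|\theta(P_\theta-P_t)-e(t)|\le S_1(\lambda^2/\theta)^{1/4}+\sqrt\theta S_2 .
$$
*Let $L(\theta)=\log(\theta/\lambda^2)$. Then for $\theta=2^{-k}\theta_0\ge100\lambda^2$,*
$$
\Big|\frac{P(-\theta,\theta)}{L(\theta)}-\frac{P(-\theta_0,\theta_0)}{L(\theta_0)}\Big|\lesssim\frac{S_1}{L(\theta)}+\frac{\sqrt{\theta_0}\,S_2}{L(\theta_0)} .
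$$

*Proof.* Let $Y(\sigma)=P(-\sigma,\sigma)$ and $S=S_1+\sqrt\sigma S_2$. Let $\langle\cdot\rangle$ be the mean over $t\in[-2\sigma,-\sigma]$ for the measure $dt/|t|$. Integration along the characteristic gives
$$
Y(2\sigma)-Y(\sigma)=\langle e\rangle\log2+O\big(S_1(\lambda^2/\sigma)^{1/4}+\sqrt\sigma S_2\big).
$$
The hypotheses give $\sigma|P_t(t,\sigma)|\lesssim S$. So on this time interval the oscillation of $P(\cdot,\theta)$ is $\lesssim S(1+\log(\sigma/\theta))$ for $\theta\le\sigma$. Integrating by parts in $t$, we get $\int_{\lambda^2}^\sigma|\langle P_t\rangle|\,d\theta\lesssim S$.

Now average the equation in $t$, and integrate it against $d\theta/\theta$ on $[\lambda^2,\sigma]$. This yields $Y(\sigma)=\langle e\rangle L(\sigma)+O(S)$. Eliminating $\langle e\rangle$,
$$
\frac{Y(2\sigma)}{L(2\sigma)}-\frac{Y(\sigma)}{L(\sigma)}=O\Big(\frac{S_1}{L(\sigma)^2}+\frac{\sqrt\sigma S_2}{L(\sigma)}\Big).
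$$
We conclude by summing over dyadic $\sigma$. ∎

### 3.5. Size of the bubble

**Proposition 3.5.** *(i) $E\approx\lambda^2\ell$. In particular $\lambda(t')\approx\lambda(t)$ for $|t'-t|\le\tau/2$.*

*(ii) At some time in $[t,t+1]$, the region $\ell^{-3}\le r\le2$ has mass $\gtrsim\lambda^2$.*

*Proof.* (i) We have $\ell\approx|\log E|$ on the time window. Let $\sigma_0=E^{\gamma/4}$, $\theta_0=\sigma_0^2$, and $\bar\lambda(t)=\sup_{[t-2\sigma_0,t]}\lambda$.

For $\theta\le\theta_0$, test the equation with $\chi\,\omega(r/\varrho)$, where $\varrho^2$ decreases at unit speed to $\theta$ during a time $\sigma_0$. Lemma 3.3 and $\int ru^i\lesssim\lambda$ give
$$
\int\omega(r/\sqrt\theta)\chi u\lesssim\bar\lambda^2/\theta+E/\sigma_0 .
$$
Moreover, with $\xi=r^2/4\theta$,
$$
\Theta_\theta=8\pi-\int\chi u+\int\big(1-(1+\xi)e^{-\xi}\big)\chi u,\qquad 0\le1-(1+\xi)e^{-\xi}\lesssim\min(\xi^2,1). \tag{3.12}
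$$
Hence $\theta|\Theta_\theta|\lesssim\bar\lambda^2+\sqrt\theta E$. By (3.11), Lemma 3.4 applies to $\Theta$, with the constant $\bar\lambda$ and with $S_1\approx\bar\lambda^2$, $S_2\approx E$.

Take $\theta\approx K\bar\lambda^2$, with $K$ large and fixed. Proposition 3.2 gives
$$
\Theta(t-\theta,\theta)=2\pi\lambda^2\log(\theta/\lambda^2)+O(\lambda^2)+o(\bar\lambda^2),\qquad\lambda=\lambda(t).
$$
Indeed, if $\lambda\gtrsim\bar\lambda$ this follows from the convergence to $Q$, and if $\lambda=o(\bar\lambda)$ both sides are $o(\bar\lambda^2)$ by (3.9). Also $\Theta(t-\theta_0,\theta_0)\approx E$ by Lemma 3.1. Therefore
$$
c\frac E\ell-\frac{C\bar\lambda(t)^2}{\log K}\le\lambda(t)^2\le C\frac E\ell+\frac{C\bar\lambda(t)^2}{\log K}.
$$
Iterate the upper bound about $1/\sigma_0$ times, starting from $\lambda^2\lesssim E$. This gives $\lambda^2\lesssim E/\ell$, and the lower bound follows. The last assertion comes from Lemma 3.1 (i).

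(ii) Integrate (3.11) over $[t,t+1]$ at $\theta=\ell^{-3}$. Since $\theta E=o(\lambda^2)$, we get $\int\theta\Theta_\theta\,dt\gtrsim\lambda^2$. In (3.12), the mass defect and the region $r\le\ell^{-3}$ contribute $O(\ell^{-3}E)=o(\lambda^2)$ to $\theta\Theta_\theta$. The claim follows. ∎

## 4. Sharp description of the singularity

Here $u$ is a fixed solution and $t\to T$, so that section 3 applies with $\eta\to0$. We place a blow up point at the origin and call $N_0$ the number of its bubbles. We let $E(t)$ be the sum of their quantities $E$, each computed in the unit $R(t)$. By Lemma 3.1,
$$
(\tau/\tau')^CE(t)\lesssim E(t')\lesssim(\tau'/\tau)^CE(t)\qquad\text{for }\tau'\ge\tau. \tag{4.1}
$$

### 4.1. Convergence of the configuration

**Proposition 4.1.** *The points $p_j=z_j/\sqrt\tau$ converge to distinct limits. Consequently, for the full set of $N$ bubbles, each $\tau/(z_j-z_k)^2\in\mathbb C$, $j\ne k$, has a limit $A_{jk}(u_0)$.*

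*Proof.* **step 1** *Decay of $E$.* Let $m(\varrho)=\int_{|x|<\varrho}u_T$. Take $K$ so large that $|z_j|\le K\sqrt\tau/16$, and set $t_\varrho=T-\varrho^2/K^2$. For $t\ge t_\varrho$ and $\varrho/4\le|x|\le4\varrho$, (K2) gives $|\nabla\phi_u|\lesssim1/\varrho$.

The function $\zeta=[(|x|-\frac14)(4-|x|)]_+^3$ satisfies $\Delta\zeta-C|\nabla\zeta|\ge-C'\zeta$. Testing with $\zeta(x/\varrho)$ gives, with a constant independent of $K$,
$$
\int_{\varrho\le|x|\le2\varrho}u(t)\lesssim m(4\varrho)-m(\varrho/4)\qquad\text{for }t_\varrho\le t<T. \tag{4.2}
$$

Away from the cores, $u$ solves a linear parabolic equation with scale invariant bounds on its coefficients, so the Harnack inequality applies. We use it twice.

First, it bounds the mass of $u(t_\varrho)$ in $B(0,2\varrho)$, outside the discs $B(z_j,R)$, by the mass in an annulus $R<r_j<2R$ at a later comparable time. That mass is $\lesssim E(t_\varrho)$. Testing with $\chi(x/\varrho)$ on $[t_\varrho,T]$ and using (4.2), we deduce
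$$
m(\varrho)\le C_KE(t_\varrho)+CK^{-2}m(4\varrho).
$$
For $K$ large, iteration and (4.1) give $m(\varrho)\lesssim E(t_\varrho)$.

Second, start from Proposition 3.5 (ii), and follow a Harnack chain through $O(\log\ell_j)$ dyadic annuli, then out to $|x|\approx\varrho$. This loses a factor $\ell_j^C$. With (4.2),
$$
m(4\varrho)-m(\varrho/4)\gtrsim E(t_\varrho)^{5/4}\gtrsim m(4\varrho)^{5/4}.
$$
Hence $m(\varrho)\lesssim|\log\varrho|^{-4}$ and $E\lesssim s^{-3}$. For small $\varrho\ge K\sqrt\tau$ we also obtain
$$
\int_{\varrho\le|x|\le2\varrho}u(t)\lesssim E(t_\varrho)\lesssim\min\big(|\log\varrho|^{-3},(\varrho^2/\tau)^CE(t)\big). \tag{4.3}
$$

**step 2** *Łojasiewicz argument.* By (3.7) and (4.3),
$$
p_s=-\nabla\mathcal W(p)+O(s^{-2}),\qquad\mathcal W(p)=-\frac14\sum_j|p_j|^2+4\sum_{j<k}\log|p_j-p_k| .
$$
The orbit stays in a compact set where $\mathcal W$ is analytic. We argue as in [HT]. For $C$ large, $H=\mathcal W(p)+Cs^{-3}$ satisfies $-H_s\gtrsim(|\nabla\mathcal W|+s^{-2})^2$. So $H$ decreases to a limit $H_\infty$, and the limit set consists of critical points at that level.

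The Łojasiewicz inequality gives $(H-H_\infty)^\vartheta\lesssim|\nabla\mathcal W|+s^{-2}$ for some $\vartheta\in[\frac23,1)$. Thus $|p_s|\lesssim-\partial_s(H-H_\infty)^{1-\vartheta}$, and $p$ converges. For bubbles at different blow up points, $A_{jk}=0$. ∎

### 4.2. The blow up speed

**Proposition 4.2.** *If $N(u_0)=1$, then (ii) and (iii) of Theorem 1.1 hold.*

*Proof.* Proposition 3.2 gives $\chi u-Q_\lambda(\cdot-z)\to0$ in $L^1$. The remaining mass in $B(0,\varrho)$ is at most $m(2\varrho)+o(1)$. Outside this disc $u(t)\to u_T$ in $L^1$, by (K3) and the tightness given by (2.2). This proves (ii).

**step 1** *The reduced system.* Let $\beta=\lambda^2/\tau$ and $b=e/\tau$, so that $b\approx\beta$ and $E\approx\beta\ell$. Let $\tilde\Theta$ be defined like $\Theta$ without the cut off.

Repeat the computation of (3.6) in the unit $R$, with a cut off at radius $E^{-c_0}$ for a small $c_0$. By (4.3), the additional mass, weighted by $r^2$, is $O(E^{9/10})$. Since there is no other bubble, the exterior field now has gradient $O(E^{2c_0})$. The error $\theta E$ of (3.11) is thus replaced by $O(E^{1+2c_0}+\lambda E^{9/10})$. In the original variables we obtain, for some $c>0$,
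$$
\theta(\tilde\Theta_\theta-\tilde\Theta_t)=e+O\big(\lambda^2(\lambda^2/\theta)^c\big)\qquad\text{for }\lambda^2\lesssim\theta\le\tau. \tag{4.4}
$$
By (3.5), $\theta\partial_\theta$ of the error obeys the same bound.

Let $Y=\tilde\Theta(t,\tau)/\tau$ and $Z=-\tilde\Theta_\theta(t,\tau)$. Both are $O(E)$, and
$$
Y_s=Y-b+O(\beta^{1+c}),\qquad Z_s=-b+O(\beta^{1+c}).
$$
Integrating from $s=\infty$ gives $0<Y\lesssim Z$. For $\theta$ a small fixed multiple of $\tau$, Lemma 3.1 and concavity give $\tau E\lesssim\tilde\Theta(t,\theta)\le\tau(Y+Z)$. So $Z\approx\beta\ell$ and $-Z_s\approx Z/\ell$. It follows that $\beta(s')\lesssim\beta(s)$ for $s'\ge s$, that $\beta(s')\approx\beta(s)$ for $|s'-s|\le\ell$, and that $Y\lesssim\beta$.

**step 2** *Integration.* Fix $t_*$ near $T$, and mark with a star the quantities at that time. Consider
$$
F(t)=\tilde\Theta(t,t_*-t)-\tilde\Theta(t,\tau)+\tau_*\tilde\Theta_\theta(t,\tau)\qquad\text{for }T-\ell_*^2\tau_*\le t\le t_*-\lambda_*^2 .
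$$
At the left end, $F=O(\tau_*^2E/\tau)=O(\lambda_*^2)$ by Taylor's formula. At the right end, $F=-\tau_*Z_*+O(\lambda_*^2)$. By (4.4), $F'=-e\,\tau_*^2/((t_*-t)\tau^2)$, up to an error of integral $O(\lambda_*^2)$. In the variable $s$ this reads
$$
Z(s)=\int_\beta^{2\log\ell}\frac{b(s-\sigma)}{e^\sigma-1}d\sigma+O(\beta)=\int_\beta^1b(s-\sigma)\frac{d\sigma}\sigma+O(\beta).
$$
Integrate over $s\in[k,k+1]$, and use $\int_k^{k+1}b(s-\sigma)ds=\int_k^{k+1}b+O(\sigma\beta)$. We get
$$
|\log\beta|\,\big(Z(k)-Z(k+1)\big)=Z(k)+O(\beta).
$$
Let $y_k=|\log Z(k)|+\log|\log Z(k)|$, so that $y_k=|\log\beta(k)|+O(1)$. The last relation becomes $y_{k+1}^2-y_k^2=2+O(1/y_k)$. Hence $|\log\beta|=\sqrt{2s}+O(1)$, which is (1.2). ∎

## 5. The linearized flow

Fix complex numbers $A=(A_{jk})_{j\neq k}$ with $A_{jk}=A_{kj}$. We say that $u$ is *$(\eta,A)$-atomic* at time $t$ if it is $\eta$-atomic and $|\tau/(\zeta_j-\zeta_k)^2-A_{jk}|\le\eta$, with $d=(1+\max|A_{jk}|)^{-1/2}$. The permutations of $A$ form a finite set, so for small $\eta$ a continuous labeling of the bubbles keeps this property.

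In this section $u$ is $(\eta,A)$-atomic, constants depend on $M$ and $A$, and $v$ is an $L^1$ solution of
$$
v_t=\mathcal L_uv:=\Delta v+\nabla\cdot(v\nabla\phi_u+u\nabla\phi_v). \tag{5.1}
$$

### 5.1. Decomposition and norms

Let $u_j=\chi_ju$. We remove the translations by writing
$$
v=w-\sum_jh_j\cdot\nabla u_j,\qquad\int\chi_j\,(x-z_j)\,w=0 .
$$
These conditions determine the $h_j$, because $\int u_j=8\pi+o(1)$. Define
$$
a_j=\int\chi_jw,\qquad V_j=\int\chi_jr_j^2w,\qquad q_j=\int\chi_j(x-z_j)^2w\in\mathbb C,\qquad X=\Big(\frac V\tau,\frac h{\sqrt\tau}\Big).
$$
The outer norm, the inner norm and the total norm are
$$
\mathfrak m=\int|w|\prod_j\omega(r_j/R),\qquad I=\max_j\sup_{0\le\varrho\le R}\Big(1+\frac{R^2}{\ell_j(\lambda_j+\varrho)^2}\Big)^{-1}\int_{\varrho\le r_j\le4R}|w|,
$$
$$
\|v\|=|X|+|a|+\mathfrak m+I .
$$
In the unit $R=1$, the definition of $I$ implies
$$
\int_{r_j\le4}r_j^2|w|\lesssim\|v\|,\qquad\Gamma_j:=\lambda_j\int_{r_j\le4}(\lambda_j+r_j)|w|\lesssim\frac{\|v\|}{\ell_j}=o(\|v\|). \tag{5.2}
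$$
We can split $w$ into the pieces $\chi(8(x-z_k))w$ and a remainder of $L^1$ norm $O(\mathfrak m)$. The $k$-th piece has mass and first moment $O(|a|+\mathfrak m)$. By (5.2) its field is $O(\|v\|/r_k)$ for $r_k\ge\frac12$.

We have $\partial_tu_j=\Delta u_j+\nabla\cdot(u_j\nabla\phi_u)+c_j$, where $c_j$ is a commutator supported in $1\le r_j\le2$. Differentiating this equation in space gives
$$
w_t=\mathcal L_uw+\sum_j\nabla\cdot(u_jF_j)+f,\qquad F_j=h_j'+\nabla^2\phi_{u-u_j}h_j-\sum_{k\ne j}\nabla^2\phi_{u_k}h_k, \tag{5.3}
$$
$$
f=\sum_jh_j\cdot\nabla c_j-\nabla\cdot\Big(\Big(u-\sum_ju_j\Big)\sum_k\nabla^2\phi_{u_k}h_k\Big).
$$
The source $f$ vanishes in the discs $r_j<1$, and $\|f\|_{L^1}=o(|h|)$ by (3.1).

### 5.2. Modulation equations

Let $\mathcal A$ be the real symmetric operator on $\mathbb R^N\times\mathbb C^N$ given by
$$
\mathcal A(V,H)=\Big(V,\ \Big(\tfrac12H_j+4\sum_{k\ne j}\overline{A_{jk}(H_j-H_k)}\Big)_j\Big).
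$$

**Lemma 5.1.** *(i) We have $|h'|+|V'|\lesssim\|v\|$. If the radii $\varrho_j(t)$ are as in Lemma 3.3 and $\Omega=\prod_j\omega(r_j/\varrho_j)$, then*
$$
\frac d{dt}\int\Omega|w|+\sum_j\frac5{\varrho_j^5}\int_{r_j<\varrho_j}r_j^3|w|\le C\sum_j\frac{\Gamma_j+\lambda_j^{2-\delta}\|v\|}{\varrho_j^4}+o(\|v\|). \tag{5.4}
$$
*(ii) For $s\le s'\le s+1$ and $\mathcal N=\sup_{[s,s']}\|v\|$,*
$$
\mathfrak m(s')\le\mathfrak m(s)+o(\mathcal N),\qquad|a(s')-a(s)|\lesssim\mathfrak m(s)+o(\mathcal N),
$$
$$
|X(s')-e^{(s'-s)\mathcal A}X(s)|\lesssim|a(s)|+\mathfrak m(s)+o(\mathcal N).
$$

*Proof.* **step 1** *Moments.* Fix $j$, put the origin at $z_j$, and split $w=w^i+w^e$ at $r=3$ as for $u$. For a polynomial $\Pi$, (5.3) gives
$$
\frac d{dt}\int\chi\Pi w=\int\chi\,\Delta\Pi\,w-2\mathcal B_\Pi(u^i,w^i)-\int\chi\nabla\Pi\cdot\big[(z'+\nabla\phi_{u^e})w+(F_j+\nabla\phi_{w^e})u\big]+O(\mathfrak m)+o(\|v\|+|h'|).
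$$
To bound the cut off errors, note that the kernel of $\mathcal B_{(1-\chi)\Pi}$ vanishes when both points lie in $r<1$. If $w$ is evaluated at $r\geq\frac12$, we use $\mathfrak m$. Otherwise $u$ is evaluated where it is small, and we expand the kernel to second order and use (5.2).

Let $\mathcal R=|a|+\mathfrak m+\sum_k\int_{r_k<1}r_k^3|w|+o(\|v\|+|h'|)$. Write $[q]$ for a real linear expression in the $q_k$ whose coefficients are bounded Lipschitz functions of time.

The field $\nabla\phi_{u^e}$ is harmonic in $r<3$. Up to $o(1)$, it is the field of the masses $8\pi$ at the other centers. So in the Taylor expansions below, second moments of $w$ enter only through the $q_k$. In particular $\nabla\phi_{w^e}(z_j)=[q]+O(\mathcal R)$.

We take successively $\Pi=1$, $|x|^2$ and $x$. We use (3.7), the orthogonality condition, and $2\mathcal B_{|x|^2}(u^i,w^i)=\frac1\pi\int u^i\int w^i$. This gives
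$$
a_j'=O(\mathfrak m)+o(\|v\|+|h'|),\qquad V_j'=-4a_j+[q]+O(\mathcal R),\qquad F_j(z_j)=[q]+O(\mathcal R).
$$
The last relation reads
$$
h_j'=4\sum_{k\ne j}\overline{\Big(\frac{h_j-h_k}{(z_j-z_k)^2}\Big)}+[q]+O(\mathcal R).
$$
Since $|q|\lesssim\|v\|$, we get $|h'|+|V'|\lesssim\|v\|$.

Finally take $\Pi=|x|^2x^2$, in complex notation. Then $\Delta\Pi=12x^2$, and the kernel of $4\pi\mathcal B_\Pi$ is $4x^2+4y^2+O(|x||y|)$. By (5.2), $2\mathcal B_\Pi(u^i,w^i)=16q_j+O(\mathcal R)$. Therefore
$$
\frac d{dt}\int\chi\Pi w=-4q_j+O(\mathcal R),\qquad\Big|\int\chi\Pi w\Big|\lesssim\mathfrak m. \tag{5.5}
$$

**step 2** *Proof of (5.4).* Kato's inequality gives
$$
|w|_t\le\Delta|w|+\nabla\cdot(|w|\nabla\phi_u)+u|w|+|\nabla u||\nabla\phi_w|+\sum_j|\nabla\cdot(u_jF_j)|+|f| .
$$
We test with $\Omega$, and Lemma 3.3 handles the first two terms. Outside the discs $r_j<1$, the other terms contribute $o(\|v\|)$, by (3.1) and the splitting of $w$ that follows (5.2).

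In the disc $r_j<1$ we use $\Omega\lesssim r^4/\varrho^4$ and (3.9). The term $u|w|$ contributes $O(\Gamma_j/\varrho^4)$. For the field of $\chi w$ we have
$$
|\nabla\phi_{\chi w}(x)|\lesssim\frac{|a_j|}{|x|}+\int\frac{|y|\,|\chi w(y)|}{|x||x-y|}dy,\qquad\int_{r<1}\frac{r^3|\nabla u(x)|}{|x-y|}dx\lesssim\frac{\lambda^{2-\delta}}{(\lambda+|y|)^{1-\delta}}.
$$
So it contributes $O(\Gamma_j+\lambda^{2-\delta}|a_j|)/\varrho^4$. The field of $(1-\chi)w$ and the term with $F_j$ contribute $O(\lambda^{2-\delta}\|v\|)/\varrho^4$.

**step 3** *Integration.* Take $\varrho_j=R$ in (5.4) and use (5.2). This gives the bound on $\mathfrak m$, and bounds the time integral of $\int r_k^3|w|$ by $C\mathfrak m(s)+o(\mathcal N)$. The bound on $a$ follows. So the time integral of $\mathcal R$ is $\lesssim|a(s)|+\mathfrak m(s)+o(\mathcal N)$.

By (5.5) and an integration by parts, the same bound holds for the integral of $q_j$ against any Lipschitz function of time. Duhamel's formula for $X_s=\mathcal AX+[q]+O(\mathcal R)$ concludes the proof. ∎

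### 5.3. Control of the cores

The next lemma says that inside each bubble $w$ is an infinitesimal dilation, whose size is fixed by $V_j$.

**Lemma 5.2.** *Consider a sequence with $\eta\to0$, and solutions $v$ of (5.1) on intervals $[t^0,t]$ with $R(t)=1$. Assume that on these intervals $\sup\|v\|\le1$ and $\sup(|a|+\mathfrak m)\to0$.*

*(i) If $t-t^0\ge1$, then for each $j$, locally uniformly in $y$,*
$$
\ell_j\lambda_j^4\,w(t,z_j+\lambda_jy)+\frac{V_j(t)}{16\pi}\Lambda Q(y)\to0 .
$$

*(ii) If $\sup|V|\to0$ and $I(t^0)\to0$, then $I(t)\to0$.*

*Proof.* Fix $j$ and freeze $\lambda=\lambda(t)$, $\ell=\ell(t)$. By Proposition 3.5, the scale stays comparable to $\lambda$ on $[t-1,t]$. Let
$$
W(\sigma,y)=\ell\lambda^4w(t+\lambda^2\sigma,z(t)+\lambda y).
$$

**step 1** *Limit in the core.* Assume first that $(t-t^0)/\lambda^2\to\infty$. For bounded $\sigma$, the bound on $I$ gives
$$
\int_{K\le|y|\le3/\lambda}|W|\lesssim(1+K)^{-2}+\ell\lambda^2 .
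$$
After rescaling, $F_j$ and the exterior field of $w$ are $O(\ell\lambda^3)$. By Proposition 3.2 and local regularity, a subsequence of $W$ converges locally uniformly, and in $L^1$ with the weight $1+|y|$, to a solution of
$$
\bar W_\sigma=\nabla\cdot(Q\nabla\mathcal M\bar W)\qquad\text{on }(-\infty,0]\times\mathbb R^2 .
$$
The limit satisfies $\int\bar W=0$, $\int y\bar W=0$, and $\int_{|y|\ge K}|\bar W|\lesssim(1+K)^{-2}$ uniformly in $\sigma$. Rescaled interior estimates then give $|\nabla^k\bar W|\lesssim(1+|y|)^{-4-k}$.

Hence $\int\bar W\mathcal M\bar W$ is bounded. Its derivative is $-2\mathcal D$, where $\mathcal D=\int Q|\nabla\mathcal M\bar W|^2$. By (K4), $\mathcal D'=-2\int\bar W_\sigma\mathcal M\bar W_\sigma\le0$. A nonnegative, nonincreasing and integrable function on $(-\infty,0]$ is zero. So $\bar W$ is stationary, and (K4) with the moment condition gives $\bar W=-\mu\Lambda Q$ for some $\mu\in\mathbb R$.

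**step 2** *Transport equation.* Let $P(t',\theta)=-\theta\int G\chi w$ and $\tilde e=\frac1{4\pi}\iint Ju^iw^i$. The computation of (3.6), applied to (5.3), gives
$$
\begin{aligned}
P_\theta-P_t={}&-\frac1{4\pi}\Big(8\pi-\int Gu^i\Big)\int Gw^i+\frac1{4\pi}\iint J_\theta u^iw^i\\
&+\frac12\int G\,(x-z)\cdot\big[(z'+\nabla\phi_{u^e})w^i+(F_j+\nabla\phi_{w^e})u^i\big]+O(\theta^{10}).
\end{aligned}
$$
Set $S=1/\ell$, so that $\int_{r\ge\varrho}|w^i|\lesssim1+S/(\lambda+\varrho)^2$. Let $\lambda^2\le\theta\le1$. We estimate the three terms in turn.

In the first term, $|8\pi-\int Gu^i|\lesssim(\lambda^2/\theta)^{1-\delta/2}$ and $|\int Gw^i|\lesssim1+S\theta^{-1}\log(e\theta/\lambda^2)$.

In the second term we use (3.5) together with
$$
\int ru^i\lesssim\lambda,\qquad\int r|w^i|\lesssim\frac S\lambda,
$$
$$
\int r\min(1,r^2/\theta)\,u^i\lesssim\lambda(\lambda^2/\theta)^{1/4},\qquad\int r\min(1,r^2/\theta)\,|w^i|\lesssim1+\frac S{\sqrt\theta}.
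$$

The third term is $O(1)$, by (3.7), (5.2) and $E\lesssim\lambda^{2-\delta}$. Altogether
$$
|\tilde e|\lesssim S,\qquad|\theta(P_\theta-P_t)-\tilde e|\lesssim S(\lambda^2/\theta)^{1/4}+\sqrt\theta .
$$
Moreover $|P(t',\lambda^2)|\lesssim S$, and the analogue of (3.12) gives $\theta|P_\theta|\lesssim S+\theta$. So Lemma 3.4 applies with $S_1\approx1/\ell$ and $S_2\approx1$.

**step 3** *Identification of $\mu$.* For $\theta=K\lambda^2$ with $K$ bounded, step 1 gives
$$
\ell P(t-\theta,\theta)=\mu K\int G_K\Lambda Q+o(1)=\mu\big(4\pi\log K+O(1)\big)+o(1).
$$
For a fixed small $\theta_0\le t-t^0$, expanding the Gaussian and using $|V'|\lesssim1$ gives
$$
P(t-\theta_0,\theta_0)=\tfrac14V_j(t)+O(\theta_0+\mathfrak m/\theta_0).
$$
Multiply the conclusion of Lemma 3.4 by $\ell$ and pass to the limit. Then let $K\to\infty$ and $\theta_0\to0$. We find $16\pi\mu=\lim V_j(t)$, which proves (i).

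Under the hypotheses of (ii), the same argument gives $\mu=0$ if $t-t^0$ stays away from $0$. If $t-t^0\to0$, take $\theta_0=t-t^0$ instead. Then $\ell|P(t^0,\theta_0)|/L(\theta_0)\lesssim I(t^0)\to0$, and again $\mu=0$. If $(t-t^0)/\lambda^2$ stays bounded, Kato's inequality and Gronwall's lemma in the rescaled variables show that $W\to0$ in $L^1$, as its initial value and sources do.

In every case, the tail bound then gives $\ell\Gamma_j(t)\to0$. The final time can be replaced by any earlier one, so this convergence is uniform on $[\max(t^0,t-\frac12),t]$.

**step 4** *The tails.* Let $\lambda\le\varrho\le\frac12$. Apply (5.4) on that interval, with $\varrho_j(t')^2=\varrho^2+t-t'$ and $\varrho_k=R$ for $k\ne j$. The initial term is $O(\mathfrak m)$ if the interval has length $\frac12$, and otherwise $O(\mathfrak m+I(t^0)(1+1/(\ell\varrho^2)))$. Since $\int\varrho_j^{-4}dt'\le\varrho^{-2}$, we obtain
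$$
\int_{\varrho\le r\le4}|w(t)|=o(1)\Big(1+\frac1{\ell\varrho^2}\Big).
$$
The range $\varrho\le\lambda$ is covered by $\Gamma_j$, and the range $\varrho\ge\frac12$ by $\mathfrak m$. Thus $I(t)\to0$. ∎

For $\eta$ small, part (ii) implies the a priori estimate
$$
\sup_{[t_0,t]}\|v\|\lesssim\|v(t_0)\|+\sup_{[t_0,t]}\big(|X|+|a|+\mathfrak m\big), \tag{5.6}
$$
whatever the length of the interval. Indeed, if it failed along a sequence with $\eta\to0$, we would stop at a time where $I$ is maximal, normalize $\sup\|v\|=1$, and contradict (ii).

### 5.4. The unstable cone

Choose $\nu\in(\frac14,\frac34)$ outside the spectrum of $\mathcal A$. Let $\Pi_\pm$ be the spectral projections on the eigenvalues above and below $\nu$, and let $n$ be the rank of $\Pi_+$. The range of $\Pi_+$ contains $\mathbb R^N\times\{0\}$. Put
$$
y=|\Pi_+X|,\qquad x=|\Pi_-X|,\qquad B=\mathfrak m+\kappa|a|.
$$
We fix $\kappa$ small, so that Lemma 5.1 gives $B(s+1)\le e^{1/8}B(s)+o(\mathcal N)$. The cone at time $t_0$ is
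$$
\mathcal C(t_0)=\{v:\ x<y,\quad B<\kappa_1y,\quad\|v\|<K_0y\}.
$$

By Proposition 3.2, $u$ has a unique and nondegenerate maximum point $x_j^*$ in $B(z_j,R)$, with $x_j^*-z_j=o(\lambda_j)$. So $\lambda_j^2$ is a $C^1$ function of $u$, and its variation in the direction $v$ is
$$
d\lambda_j^2(v)=-\tfrac18\lambda_j^4\,v(x_j^*)=-\tfrac18\lambda_j^4\,w(x_j^*).
$$

**Proposition 5.3 (Expansion).** *There are constants $\kappa_1,K_0,c$ and $\eta(A)>0$ such that the following holds for $\eta\le\eta(A)$. Let $\tau_0=T-t_0$.*

*(i) There is an $n$-dimensional space of functions in $C_c^\infty$, of zero mass, whose nonzero elements lie in $\mathcal C(t_0)$.*

*(ii) Let $\mathcal V$ be an $n$-dimensional space of solutions of (5.1) whose nonzero elements lie in $\mathcal C(t_0)$ at time $t_0$. If $\tau\le c\tau_0$, the map $v\mapsto(d\lambda_j^2(v(t)))_j$ is onto $\mathbb R^N$. Moreover $(1,0,\dots,0)$ has a preimage with*
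$$
y(t_0)\lesssim\frac{\ell_1}\tau\Big(\frac\tau{\tau_0}\Big)^\nu .
$$

*Proof.* We choose $\kappa_1$ first, then $K_0$, then $\eta$.

(i) Fix a smooth radial $\varphi$, supported in $\frac12<|x|<1$, with $\int\varphi=0$ and $\int|x|^2\varphi=1$. In the unit $R=1$ take
$$
w=\sum_jV_j\,\rho^{-4}\varphi\big((x-z_j)/\rho\big),
$$
and let $X$ range over the image of $\Pi_+$. Then $\Pi_-X=0$, $a=0$, $\mathfrak m\lesssim\rho^2y$ and $I\lesssim\rho^{-2}y$. Given $\kappa_1$, it suffices to take $\rho$ small and then $K_0$ large.

(ii) Let an index $k$ denote the value at $s_0+k$, and let $\varepsilon_0$ be half the distance from $\nu$ to the spectrum of $\mathcal A$. We show by induction that
$$
x_k\le y_k,\qquad B_k\le\kappa_1y_k,\qquad y_k\ge e^\nu y_{k-1}.
$$
If this holds up to $k$, then (5.6) and Lemma 5.1 give $\sup_{[s_0,s_0+k+1]}\|v\|\lesssim K_0y_k$. Lemma 5.1 then yields
$$
y_{k+1}\ge(e^{\nu+\varepsilon_0}-C\kappa_1-o(1))y_k,\qquad x_{k+1}\le(e^{\nu-\varepsilon_0}+C\kappa_1+o(1))y_k,\qquad B_{k+1}\le e^{1/8}B_k+o(1)y_k .
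$$
For $\kappa_1$ and then $\eta$ small, the induction closes. It also gives $B_k\le(e^{-k/8}\kappa_1+o(1))y_k$. By Lemma 5.1 again, at all times $t\ge t_0$,
$$
y(t)\gtrsim(\tau_0/\tau)^\nu y(t_0),\qquad\sup_{[t_0,t]}\|v\|\lesssim y(t),\qquad|a|+\mathfrak m\lesssim\big((\tau/\tau_0)^{1/8}+o(1)\big)y(t).
$$
Apply Lemma 5.2 (i) on the last interval of length $R^2$, and recall that $\Lambda Q(0)=16$. For $c$ and $\eta$ small,
$$
\Big|\big(8\pi\ell_j\,d\lambda_j^2(v)-V_j\big)_j\Big|\le\tfrac12\,\tau\,y(t).
$$
So replacing each $V_j$ by $8\pi\ell_jd\lambda_j^2(v)$ in $\Pi_+X(t)$ defines a linear map from $\mathcal V$ to the image of $\Pi_+$, whose value at $v$ has norm at least $y(t)/2$. Both spaces have dimension $n$, so this map is an isomorphism. The claim follows. ∎

## 6. Proof of Theorem 1.1

### 6.1. Reaching the cone from the initial time

**Lemma 6.1.** *Let $u_0$ be a Schwartz function and $t_0<T$. Let $v(0)$ range over the functions of zero mass in $C_c^\infty$. Then the values $v(t_0)$ of the solutions of (5.1) are dense in the functions of zero mass in $L^1$.*

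*Proof.* The solution $u$ is bounded in the Schwartz class on $[0,t_0]$. The function $\tilde v=(1+|x|^2)v$ solves $\tilde v_t=\Delta\tilde v+\mathcal K(t)\tilde v$. Here $\mathcal K$ is a first order operator with $C^1_b$ coefficients, plus a bounded operator on $L^2$. For the nonlocal term this follows from $\|\nabla\phi_v\|_{L^4}\lesssim\|v\|_{L^{4/3}}\lesssim\|\tilde v\|_{L^2}$.

The adjoint equation has the same form. The backward uniqueness theorem of Lions and Malgrange [LM] applies to any solution of $\|\psi_t+\Delta\psi\|_{L^2}\lesssim\|\psi\|_{H^1}$, so the adjoint propagator is injective. Hence the propagator has dense range in the weighted $L^2$ space, and thus in $L^1$. As it preserves the mass, we correct the mass of an approximating sequence with a vanishing multiple of a fixed function. ∎

### 6.2. Conclusion

Let $\mathcal G=\{u_0\in X_M:\ N(u_0)=1\}$. It is open by Proposition 2.2. Its elements satisfy (i) by definition, and (ii) and (iii) by Proposition 4.2. Suppose that $\mathcal G$ is not dense.

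**step 1** *Uniformity.* There is a nonempty open set on which $N\ge2$. By upper semicontinuity, $N$ equals its minimum over that set on a nonempty open subset $\mathcal U$.

Cover the space of matrices $A$ by countably many balls, with centers $A^i$ and radii $\eta(A^i)/2$. Let $\mathcal U_{i,k}$ be the set of $u_0\in\mathcal U$ whose solution is $(\eta(A^i),A^i)$-atomic at all times of $[(1-\frac1k)T,T)$. These sets are closed in $\mathcal U$, because $T$ and the flow are continuous. They cover $\mathcal U$ by (K3) and Proposition 4.1.

By Baire's theorem, one of them contains a nonempty open set $\mathcal U'$. Pick a positive Schwartz function $u_0\in\mathcal U'$, and a time $t_0$ with $T-t_0<T/(200k)$.

**step 2** *A finite dimensional family.* At the fixed time $t_0$, the quantities defining the cone are continuous on $L^1$. By Proposition 5.3 (i) and Lemma 6.1, there is a linear map $\iota$ from $\mathbb R^n$ to the functions of zero mass in $C_c^\infty$ with the following property. For $\xi\ne0$, the solution of (5.1) issued from $\iota\xi$ lies in $\mathcal C(t_0)$ at time $t_0$.

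Let $u^\alpha$ be the solution issued from $u_0+\iota\alpha$, and $T(\alpha)$ its blow up time. By continuity, there is $\varepsilon>0$ such that for $|\alpha|\le\varepsilon$:

- $u_0+\iota\alpha\in\mathcal U'$;
- $\xi\cdot\nabla_\alpha u^\alpha(t_0)$ lies in the cone of $u^\alpha$ for all $\xi\neq0$, with $y(t_0)\gtrsim|\xi|$;
- $|T(\alpha)-T(0)|$ is as small as we wish compared with $T(0)-t_0$.

Label the bubbles continuously in $(\alpha,t)$. From now on constants may depend on $u_0$, $t_0$ and $\iota$.

**step 3** *Deformation.* Fix $t<T(0)$ close to $T(0)$, and let
$$
\mathcal P=\{|\alpha|<\varepsilon:\ T(\alpha)>t\}.
$$
On this open set the scales $\lambda_j=\lambda_j(\alpha,t)$ are $C^1$ functions of $\alpha$. By Proposition 5.3 (ii), the differentials of $\lambda_1^2$ and $\lambda_2^2$ are independent. Let $\xi(\alpha)$ be the vector of least norm with
$$
\xi\cdot\nabla_\alpha\lambda_1^2=-1,\qquad\xi\cdot\nabla_\alpha\lambda_2^2=0 .
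$$
This is a continuous vector field. With $\tau=T(\alpha)-t\ge\lambda_1^2$, it satisfies
$$
|\xi(\alpha)|\lesssim\tau^{\nu-1}\log(\tau/\lambda_1^2)\lesssim(\lambda_1^2)^{\nu-1}.
$$

Let $\alpha(\sigma)$, $0\le\sigma<\sigma_*$, be a maximal integral curve of $\xi$ in $\mathcal P$ starting from $0$. Along it $\lambda_1^2$ decreases at unit speed, so $\sigma_*\le\lambda_1(0,t)^2$. The length of the curve is
$$
\lesssim\int_0^{\lambda_1(0,t)^2}\sigma^{\nu-1}d\sigma\lesssim\lambda_1(0,t)^{2\nu},
$$
which is less than $\varepsilon/2$ if $t$ is close enough to $T(0)$. Along the curve $\lambda_2$ is constant, and so
$$
T(\alpha(\sigma))-t\ge\lambda_2(0,t)^2>0 .
$$
Since $T$ is continuous, the curve stays in a compact subset of $\mathcal P$ and converges there as $\sigma\to\sigma_*<\infty$. By Peano's theorem it extends beyond $\sigma_*$, which contradicts its maximality.

Hence $\mathcal G$ is dense, and Theorem 1.1 is proved. ∎
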